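\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\mmse}{\mathsf{mmse}}
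\newcommand{\ii}{\mathsf{i}}
\newcommand{\jj}{\mathsf{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\asp}{\alpha_{\mathrm{sp}}}

\title{Bayes-Optimal Learning of Extensive-Width Neural Networks:\\ Universal Phase and Specialization Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Several recent papers ask how well a two-layer network with $k\asymp d$ hidden units and $d$ inputs can be learned from $n\asymp kd$ noisy samples. The answer is known for the quadratic activation. For other activations, Barbier, Camilli, Nguyen, Pastore and Skerk predicted two phases separated by a discontinuous transition. In the first, the Hermite components of degree at least three act as noise and the hidden units cannot be estimated. In the second, they can. We prove this picture for every non-affine Lipschitz activation, including ReLU, with spherical weights, equal readouts and Gaussian label noise. We compute the mutual information and the optimal generalization error explicitly in the first phase. At every sample ratio we give a two-parameter variational formula, whose only non-explicit ingredient is the mutual information of one Gaussian matrix model that does not depend on the activation. We do not prove that this last quantity converges, so the transition point is defined along subsequences, between explicit positive bounds. The proof adapts the coupled-replica method that Brennan, Bresler and Huang developed for masked Wishart matrices.
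\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

A classical finding in the statistical mechanics of learning is that a committee machine is learned in two stages \cite{Sch93,AMB18}. With few samples, the best estimator sees only the average of the hidden units. Past a critical sample size it \emph{specializes} and begins to tell the units apart. When the number $k$ of units is fixed and the sample size $n$ is proportional to the input dimension $d$, this is governed by a variational problem over $k\times k$ matrices.

The situation changes when $k$ is proportional to $d$. Consider the network
\[
f_W(x)=\frac1{\sqrt k}\sum_{a=1}^k\sigma(\la w_a,x\ra)
\]
with unit vectors $w_a\in\R^d$ and Gaussian input $x$. Its Hermite component of degree $p$ is determined by the tensor $\sum_a w_a^{\otimes p}$. The linear component is learned once $n\gg d$. The quadratic component is a Wishart-type matrix of rank $\asymp d$, and learning it takes $n\asymp d^2$ samples. The components of degree $p\ge3$ have about $d^p$ coordinates but depend on only $kd$ parameters. At $n\asymp kd$ it is therefore unclear whether they are signal or noise.

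This question goes back to Cui, Krzakala and Zdeborov\'a \cite{CKZ23}. Maillard et al.\ \cite{MTM24} answered it for the quadratic activation, which has no higher components, and left general activations open. Barbier et al.\ \cite{BCN25a,BCN25b} then predicted the following picture by nonrigorous methods. Below a critical value of $n/kd$ lies a \emph{universal phase}. There the network is learned exactly as well as a quadratic network with extra label noise, and the $w_a$ cannot be estimated. At the critical value the generalization error drops discontinuously, and a \emph{specialized phase} begins.

We prove this picture for every Lipschitz activation that is not affine. The main result, Theorem~\ref{thm:main}, is a variational formula for the mutual information at every value of $n/kd$. It reduces the network to a Gaussian matrix model that does not involve $\sigma$. Theorem~\ref{thm:transition} deduces the two phases and the jump between them, and Corollary~\ref{cor:explicit} gives explicit limits in the universal phase. The case of interest is a nonzero second Hermite coefficient, as for ReLU, because a matrix of extensive rank then interacts with the higher tensors. To our knowledge, no limit of this kind was previously proved for such an activation.

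Two limitations should be stated. First, the mutual information of the matrix model is explicit only on the slice that describes the universal phase, and elsewhere we do not prove that it converges. The critical value is thus defined along subsequences, and we bound it above and below without computing it. Second, the predictions of \cite{BCN25a,BCN25b} also cover other weight priors, unequal readouts and other output channels, which we do not treat.

Our method comes from a different problem. To compare masked Wishart matrices with Gaussian ones, Brennan, Bresler and Huang \cite{BBH21} expose the data step by step and view each conditional law as a mixture. A second moment computation then produces two replicas of the latent vectors, coupled through the data already seen. Their key idea is to expand the overlap of the replicas and to bound \emph{each term} under its own stronger coupling. We follow this plan with the Hermite expansion. The main new step is to choose the stronger coupling according to the \emph{realized value} of the overlap matrix, from a family of $e^{o(d^2)}$ candidates.

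\paragraph{Organization.}
Section~\ref{sec:formula} states the variational formula and Section~\ref{sec:phases} its consequences for the phase diagram. Section~\ref{sec:overview} outlines the proof and collects the tools. Section~\ref{sec:samples} replaces the samples by a Gaussian observation of $f_W$, and Section~\ref{sec:higher} analyzes the terms of degree at least three. Section~\ref{sec:proofs} proves the theorems. Two routine proofs are deferred to Appendix~\ref{app:deferred}.

\subsection{Related Work}

The mutual information was determined for one hidden unit by Barbier et al.\ \cite{BKM19} and for fixed width by Aubin et al.\ \cite{AMB18}. For extensive width and $n\asymp d$, Cui et al.\ \cite{CKZ23} predicted that the network is equivalent to a noisy linear model. Camilli, Tieplova and Barbier \cite{CTB23} proved such an equivalence for sample sizes well below $d^2$. For $n\asymp d^2$, the prediction of \cite{MTM24} for quadratic networks was made rigorous by Xu, Maillard, Zdeborov\'a and Krzakala \cite{XMZK25}. This is the closest rigorous work. A purely quadratic network with Gaussian weights is invariant under rotations that mix the hidden units, so it never specializes. The specialized branch in \cite{BCN25a} is offered there as an approximation, and we make no claim that it agrees with ours.

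The explicit part of our formula comes from denoising a Gaussian Wishart matrix \cite{MKMZ22,PBM24}; see \cite{BCKO25} for an overview. Reductions of a matrix-valued overlap to a scalar are known for spiked matrices of rank $o(\sqrt{\log d})$ \cite{BKR24} and for tensors of even order and fixed rank \cite{MR26}. Lemma~\ref{lem:overlap} gives such a reduction at rank $\asymp d$ for all orders $p\ge3$, in the presence of a matrix observation.

Besides \cite{BBH21}, we borrow several ideas. Showing that each new label is conditionally Gaussian follows Reeves and Pfister \cite{RP19}, who treated linear models. Lemma~\ref{lem:interp} is a discrete form of the adaptive interpolation of Barbier and Macris \cite{BM19}, read as a Hamilton--Jacobi equation in the manner of Mourrat \cite{Mou21}. Lemma~\ref{lem:converse} is a change of measure of the kind used for strong converses in information theory \cite{VH94}. Our central limit estimate is a second order Poincar\'e inequality \cite{Cha09}. The chain rule with posterior replicas has also been used recently for random geometric graphs \cite{MWX26,DMS26}.

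\subsection{Notation}

Limits are taken as $d\to\infty$. Constants $c,C>0$ may depend on fixed parameters but not on $d$. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for Hilbert norms and inner products: Frobenius for matrices and tensors, and $L^2(\cN(0,I_d))$ for functions of $x$. The operator and nuclear norms are $\|\cdot\|_{\op}$ and $\|\cdot\|_*$. We put $\mmse(\Theta\mid D)=\E\|\Theta-\E[\Theta\mid D]\|^2$. \emph{Replicas given $D$} are two conditionally independent samples $W,W'$ from the posterior, of which the first is the true $W$.

\section{Mutual Information at Quadratic Sample Size}
\label{sec:formula}

Fix $\gamma,\Delta>0$ and a Lipschitz function $\sigma:\R\to\R$ that is not affine. Let $k=k_d$ satisfy $k/d\to\gamma$, and write $N=kd$.

\begin{definition}[Network model]
Let $W\in\R^{d\times k}$ have independent columns $w_a$, uniform on the unit sphere. Let $x_i\sim\cN(0,I_d)$ and $z_i\sim\cN(0,1)$ be independent of each other and of $W$. The data are $D_n=(x_i,y_i)_{i\le n}$, where $y_i=f_W(x_i)+\sqrt\Delta\,z_i$. For $\alpha>0$ and $n=\lfloor\alpha N\rfloor$, the mutual information per parameter and the Bayes generalization error are
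\[
\cI_d(\alpha)=\frac1N I(W;D_n),\qquad \cE_d(\alpha)=\mmse(f_W\mid D_n).
\]
\end{definition}

Let $c_p$ be the coefficients of $\sigma$ in the orthonormal Hermite basis. Subtracting a known constant from the labels, we may assume $c_0=0$. Define
\[
g(q)=\sum_{p\ge3}c_p^2q^p,\qquad T_p(W)=\frac1{\sqrt k}\sum_{a=1}^kw_a^{\otimes p}.
\]
Since $\sigma$ is Lipschitz, $\sum_ppc_p^2<\infty$ and $g\in C^1[-1,1]$. Since $\sigma$ is also not affine, it is not a polynomial, so $g(q)>0$ for $q>0$. The correspondence $f_W\leftrightarrow(c_pT_p(W))_{p\ge1}$ preserves inner products.

For $p\ge3$ and replicas $W,W'$ given $D_n$, we measure specialization by
\[
\rho_{p,d}(\alpha)=\frac1k\,\E\sum_{a,b}\la w_a,w'_b\ra^p=\E\big\|\E[T_p\mid D_n]\big\|^2 .
\]
This is nondecreasing in $\alpha$ and does not depend on how the units are labeled. If it stays bounded away from zero, then a posterior sample has correlation of order one with a positive fraction of the units. In the other direction, let $U=U(D_n)\in\R^{d\times k}$ be any estimator with unit columns and $\|U\|_{\op}\le C$. Then \eqref{eq:tensor} below gives
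\[
\frac1k\,\E\sum_{a,b}\la w_a,u_b\ra^4=\E\big\la\E[T_4\mid D_n],T_4(U)\big\ra\le C\sqrt{\rho_{4,d}(\alpha)} .
\]
So $\rho_{4,d}\to0$ rules out weak recovery of the units.

\subsection{The Gaussian Matrix Model}

\begin{definition}
Let $\tilde W,G'\in\R^{d\times k}$ have i.i.d.\ $\cN(0,1/d)$ entries. Let $G\in\R^{d\times d}$ be symmetric with $G_{ij}\sim\cN(0,(1+\delta_{ij})/d)$ for $i\le j$, all these variables being independent. For $\lambda,s\ge0$ and $q\in[0,1]$, put
\[
\iota_d(\lambda,s)=\frac1N I\big(\tilde W;\ \sqrt\lambda\,\tilde W\tilde W^\top+G,\ \sqrt s\,\tilde W+G'\big),\qquad
\phi_d(\lambda,q)=\sup_{s\ge0}\Big\{\iota_d(\lambda,s)-\frac s2(1-q)\Big\}.
\]
\end{definition}

By the I-MMSE formula \eqref{eq:immse}, $\iota_d$ is concave in each variable, with $0\le\partial_\lambda\iota_d\le\frac14(1+\frac1d)$ and $0\le\partial_s\iota_d\le\frac12$. In particular $\phi_d(\lambda,0)=\iota_d(\lambda,0)$. The limit of this slice is known \cite{MKMZ22,PBM24}; we use the normalization of \cite{BCKO25}. Let $\mu_\lambda$ be the limiting spectral density of $\sqrt\lambda\,\tilde W\tilde W^\top+G$, a free convolution of a scaled Marchenko--Pastur law with the semicircle law. Then
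\begin{equation}
\label{eq:iota0}
\iota_d(\lambda,0)\to\iota_0(\lambda)=\frac1{8\gamma}+\frac1{2\gamma}\iint\log|u-v|\,\mu_\lambda(u)\mu_\lambda(v)\,du\,dv,
\qquad
\iota_0'(\lambda)=\frac{1-\frac{4\pi^2}3\int\mu_\lambda^3}{4\gamma\lambda}.
\end{equation}

\subsection{Result for General Activations}

For $r>0$ and $q\in[0,1]$, define the potential
\begin{equation}
\label{eq:potential}
\Psi_d(\alpha;r,q)=\phi_d(2c_2^2r,q)+\frac r2\big(\Delta+g(1)-g(q)\big)-\frac\alpha2\Big(1+\log\frac{r\Delta}\alpha\Big).
\end{equation}

\begin{theorem}
\label{thm:main}
For every $\alpha>0$,
\[
\cI_d(\alpha)=\min_{r>0,\ 0\le q\le1}\Psi_d(\alpha;r,q)+o(1).
\]
\end{theorem}

Call a sequence of dimensions \emph{regular} if $\iota_d$ converges pointwise along it. The functions $\iota_d$ are uniformly Lipschitz and vanish at the origin, so every sequence has a regular subsequence. Along a regular sequence we denote the limit by $\iota$, and we define $\phi$ and $\Psi$ from $\iota$ by the same formulas. Let $q_*(\alpha)$ be the largest $q$ that occurs in a minimizer of $\Psi(\alpha;\cdot,\cdot)$. The next theorem identifies the two parameters.

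\begin{theorem}
\label{thm:observables}
The following hold along every regular sequence.
\begin{enumerate}[label=(\alph*)]
\item For every $\alpha>0$, $\cI_d(\alpha)\to\cI(\alpha):=\min_{r,q}\Psi(\alpha;r,q)$.
\item For all but countably many $\alpha$, all minimizers have the same first coordinate $r_*(\alpha)$. At every such $\alpha$, we have $\cE_d(\alpha)\to\alpha/r_*(\alpha)-\Delta$.
\item For every $\alpha>0$ and $p\ge3$, $\limsup\rho_{p,d}(\alpha)\le q_*(\alpha)^p$. If $c_p\ne0$, then $\rho_{p,d}(\alpha)\to q_*(\alpha)^p$ for almost every $\alpha$.
\end{enumerate}
\end{theorem}

\section{The Universal Phase and the Specialization Transition}
\label{sec:phases}

At $q=0$ the potential has the explicit limit
\[
\Psi_0(\alpha;r)=\iota_0(2c_2^2r)+\frac r2\big(\Delta+g(1)\big)-\frac\alpha2\Big(1+\log\frac{r\Delta}\alpha\Big).
\]
Put $\cI_0(\alpha)=\min_{r>0}\Psi_0(\alpha;r)$. Up to the additive constant $\frac\alpha2\log(1+g(1)/\Delta)$, this is the potential of a quadratic network with noise variance $\Delta+g(1)$. It thus describes a network whose components of degree at least three have been replaced by independent noise. Define
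\begin{gather*}
r_0=\frac{\gamma}{8(1+\gamma)g(1)},\qquad r_1=\inf_{0<q<1}\frac{-q-\log(1-q)}{g(q)},\\
\alpha_-=\Delta r_0,\qquad \alpha_+=\big(\Delta+c_2^2+g(1)\big)r_1 .
\end{gather*}

\begin{theorem}
\label{thm:transition}
Along every regular sequence there is a threshold $\asp\in[\alpha_-,\alpha_+]$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\alpha<\asp$, then every minimizer of $\Psi$ has $q=0$, we have $\cI(\alpha)=\cI_0(\alpha)$, and $\rho_{p,d}(\alpha)\to0$ for every $p\ge3$.
\item If $\alpha>\asp$, then $\cI(\alpha)<\cI_0(\alpha)$, and $\liminf\rho_{p,d}(\alpha)\ge(\alpha_-/\asp)^p$ for every $p\ge3$ with $c_p\neq0$.
\item The limiting generalization error has a downward jump at $\asp$.
\end{enumerate}
\end{theorem}

The lower bound in (b) does not vanish as $\alpha\downarrow\asp$, so the overlap jumps too. Below $\alpha_-$, no subsequence is needed.

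\begin{corollary}
\label{cor:explicit}
Let $\alpha<\alpha_-$. Then $\cI_d(\alpha)\to\cI_0(\alpha)$, and $\rho_{p,d}(\alpha)\to0$ for every $p\ge3$. For all but countably many such $\alpha$, the function $\Psi_0(\alpha;\cdot)$ has a unique minimizer $r$, and
\[
\cE_d(\alpha)\to\frac\alpha r-\Delta,\qquad\text{where}\qquad
\alpha=r\big(\Delta+g(1)\big)+\frac1{2\gamma}\Big(1-\frac{4\pi^2}3\int\mu_{2c_2^2r}^3\Big).
\]
\end{corollary}

For ReLU, $c_2^2=\frac1{4\pi}$ and $g(1)=\frac{\pi-3}{4\pi}$, so the corollary covers all $\alpha\le11\gamma\Delta/(1+\gamma)$. We have not tried to optimize $\alpha_\pm$.

\section{Technical Overview}
\label{sec:overview}

\subsection{Gaussian Observations and Concentration}

\paragraph{Gaussian observations.}
Let $\Theta=\Theta(W)$ take values in a separable Hilbert space. An \emph{observation of $\Theta$ at strength $t$} is $V=\sqrt t\,\Theta+Z$, where $Z$ is fresh white noise. Independent observations of the same $\Theta$ are equivalent to a single one at the sum of their strengths. The matrix model observes $\tilde W\tilde W^\top$ at strength $\lambda d/2$ and $\tilde W$ at strength $sd$.

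Let $D$ be any other data, let $\hat\Theta=\E[\Theta\mid D,V]$, and let $\Theta'$ be the value of $\Theta$ at a replica given $(D,V)$. Then \cite{GSV05,PP09}
\begin{equation}
\label{eq:immse}
\frac{d}{dt}I(W;D,V)=\frac12\mmse(\Theta\mid D,V),\qquad
\frac d{dt}\mmse(\Theta\mid D,V)=-\E\la\Theta-\hat\Theta,\Theta'-\hat\Theta\ra^2 .
\end{equation}
For jointly defined finite-dimensional inputs $\Theta_0,\Theta_1$, the derivative of the mutual information along the segment $\Theta_u$ between them is $\E\la\Theta_u-\hat\Theta_u,\Theta_1-\Theta_0\ra$. Hence
\begin{equation}
\label{eq:continuity}
\big|I(\Theta_1;\Theta_1+Z)-I(\Theta_0;\Theta_0+Z)\big|^2\le\E\|\Theta_1-\Theta_0\|^2\cdot\max_{u\in\{0,1\}}\E\|\Theta_u\|^2 .
\end{equation}

\paragraph{Information density.}
We write $\ii(W;D)=\log\frac{dP_{D\mid W}}{dP_D}(D)$, whose mean is $I(W;D)$. If $D=\Phi(W)+Z$ and $W$ has prior $P$, then
\begin{equation}
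\label{eq:density}
\ii(W;D)=-\log\int\exp\Big(\la\Phi(w)-\Phi(W),Z\ra-\frac12\|\Phi(w)-\Phi(W)\|^2\Big)\,dP(w).
\end{equation}

\paragraph{The weights.}
A product of spheres in $\R^d$ satisfies $\Var F\le\E\|\nabla F\|^2/(d-1)$. It also satisfies $\P(|F-\E F|>u)\le2e^{-(d-2)u^2/2}$ for $1$-Lipschitz $F$ \cite{Led01}. Put $K_0=4+2\sqrt\gamma$. Writing $W$ as a Gaussian matrix with normalized columns gives $\P(\|W\|_{\op}>K_0)\le e^{-cd}$ for large $d$. Since $\|W\|_{\op}\le\sqrt k$, all moments of $\|W\|_{\op}$ are bounded.

Multiplying a matrix entrywise by a correlation matrix cannot increase its operator norm. Applying this to Gram matrices, and telescoping for the second bound, gives
\begin{equation}
\label{eq:tensor}
\begin{aligned}
\|T_p(W)\|&\le\|W\|_{\op}&&(p\ge1),\\
\|T_p(W)-T_p(W')\|&\le\frac p{\sqrt k}\max(\|W\|_{\op},\|W'\|_{\op})\,\|W-W'\|&&(p\ge2).
\end{aligned}
\end{equation}
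Since $\E|\la w_1,w_2\ra|^3=O(d^{-3/2})$, we have $\E\|T_p\|^2=1+O(d^{-1/2})$ uniformly in $p\ge3$. Finally, $f_W$ is centered and $C\|W\|_{\op}$-Lipschitz in $x$, so $\E f_W(x)^4\le C$.

\subsection{Proof Outline}

\paragraph{Step 1: Chain rule and second moment.}
We add the samples one at a time. Given the past, the next label is a mixture over the posterior of $W$. A second moment computation with two replicas shows that this mixture is close to a Gaussian. The samples can then be traded for a Gaussian observation of $f_W$.

\paragraph{Step 2: Expansion of the overlap.}
With $Q=W^\top W'$, the overlap of two replicas is
\[
\la f_W,f_{W'}\ra=\frac1k\sum_{p\ge1}c_p^2\sum_{a,b}Q_{ab}^p .
\]
The term $p=1$ carries only $o(N)$ information. The term $p=2$ receives a contribution of order one from entries $Q_{ab}$ of size $d^{-1/2}$, and we leave it inside the matrix model. The terms $p\ge3$ see only the entries of order one, of which there are $O(k)$.

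\paragraph{Step 3: Tailored couplings.}
After rounding, the large entries of $Q$ form one of $e^{o(N)}$ patterns. For each pattern we choose matrices $A$ and reveal a weak observation of $WA$. This shows that the pattern has probability at most $e^{-cN}$ unless it is consistent with a single scalar overlap. A union bound gives $Q\approx qI$ in the entrywise $\ell^3$ norm. The terms $p\ge3$ can then be traded for a Gaussian observation of $W$.

\subsection{Handling Latent Information by Stronger Couplings}

In \cite{BBH21}, revealing more information bounds the \emph{mean} of a replica product, by Jensen's inequality. Our union bound needs a version that holds with overwhelming probability.

\begin{lemma}[Tail Bounds from a Stronger Coupling]
\label{lem:converse}
Let $V$ be an observation of a bounded $\Theta(W)$ at strength $t$, and put $\jj=\ii(W;D,V)-\ii(W;D)$. Let $\hat\Theta$ be a function of $D$ and of independent randomness. Then for every $L>0$,
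\[
\P\Big(\|\Theta-\hat\Theta\|^2\le\mmse(\Theta\mid D,V)-\frac{6L}t\Big)\le\P(\jj<\E\jj-L)+e^{-L}+e^{-L^2/(4\E\jj)} .
\]
Moreover, $\E\jj\le\frac t2\E\|\Theta\|^2$.
\end{lemma}

\begin{proof}
Adding the independent randomness to $D$ does not change $\jj$. By \eqref{eq:immse},
\[
\frac t2\mmse(\Theta\mid D,V)\le\E\jj\le\frac t2\E\|\Theta\|^2 .
\]
Given $D$, let $U$ be the likelihood ratio, evaluated at $V$, of the law of $\sqrt t\,\hat\Theta+Z$ with respect to the conditional law of $V$. Then $\E U\le1$, so $\P(\log U>L)\le e^{-L}$. A direct computation gives
\[
\frac t2\|\Theta-\hat\Theta\|^2+\sqrt t\,\la\Theta-\hat\Theta,Z\ra=\jj-\log U .
\]
On the event in the statement, the first term on the left is at most $\E\jj-3L$. If also $\jj\ge\E\jj-L$ and $\log U\le L$, then the second term is at least $L$. Given $(W,D)$, that term is a centered Gaussian, and on the event its variance is at most $2\E\jj$.
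\end{proof}

\subsection{From Increments to a Variational Formula}

Both trades in the outline use the following deterministic lemma, proved in Appendix~\ref{app:deferred}.

\begin{lemma}
\label{lem:interp}
Let $H$ be concave, nondecreasing and $C^1$ on $[0,K]$. Let $F_0,\dots,F_\ell$ be concave $C^1$ functions on $[0,\infty)$ with $0\le F_j'\le K$. For $h>0$ and $T=\ell h$, define
\[
\delta_j(r)=H(F_j'(r))-\frac{F_{j+1}(r)-F_j(r)}h,\qquad
\bar\delta=\max_{j<\ell}\int_0^{1+TH'(0)}|\delta_j(r)|\,dr .
\]
Then for every $\eta\in(0,1]$,
\[
\Big|F_\ell(0)-\min_{e\in[0,K]}\big\{F_0(TH'(e))+T\big(H(e)-eH'(e)\big)\big\}\Big|\le K\eta+\frac T\eta\big(\bar\delta+hKH'(0)^2\big).
\]
\end{lemma}

\section{Main Argument: From Samples to a Gaussian Observation}
\label{sec:samples}

Fix $p\ge3$ and $t\in[0,1]$. Let $D_{j,r}$ consist of the first $j$ samples, an observation of $f_W$ at strength $rN$, and an observation of $T_p$ at strength $tN$. The last observation is needed only for Theorem~\ref{thm:observables}(c). All estimates in this section are uniform over $j\le CN$ and $r\le C$.

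\begin{proposition}
\label{prop:samples}
For $n=\lfloor\alpha N\rfloor$,
\[
\frac1NI(W;D_{n,0})=\min_{r>0}\Big\{\frac1NI(W;D_{0,r})+\frac{r\Delta}2-\frac\alpha2\Big(1+\log\frac{r\Delta}\alpha\Big)\Big\}+o(1).
\]
\end{proposition}

Let $f,f'$ be the networks of two replicas given $D_{j,r}$. Write
\[
m=\E[f\mid D_{j,r}],\qquad e_j(r)=\E\|f-m\|^2,\qquad K=\sup_d\E\|f\|^2<\infty .
\]

\subsection{Concentration of the Coupled Overlap}

\begin{lemma}
\label{lem:variance}
We have $\Var\,\ii(W;D_{j,r})\le Cd^3$.
\end{lemma}

The proof is in Appendix~\ref{app:deferred}.

\begin{lemma}
\label{lem:theta}
Let $\theta_j(r)=\E\big|\|f-m\|^2-e_j(r)\big|+\E|\la f-m,f'-m\ra|$. For every fixed $R$, we have $\max_j\int_0^R\theta_j(r)\,dr\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:immse}, $\int_0^\infty\E\la f-m,f'-m\ra^2\,dr\le K/N$. This handles the second term.

For the first, fix $\eta>0$. Apply Lemma~\ref{lem:converse} with $\Theta=f$, $\hat\Theta=m$, strength $\eta N$ and $L=d^{7/4}$. By Lemma~\ref{lem:variance} and Chebyshev's inequality, $\|f-m\|^2\ge e_j(r+\eta)-o(1)$ with probability $1-o(1)$. Since $\|f-m\|^2$ has mean $e_j(r)$,
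\[
\E\big|\|f-m\|^2-e_j(r)\big|=2\,\E\big(e_j(r)-\|f-m\|^2\big)_+\le2\big(e_j(r)-e_j(r+\eta)\big)+o(1).
\]
The function $e_j$ is nonincreasing with values in $[0,K]$, so the integral of the right side is at most $2K\eta+o(1)$. Now let $\eta\to0$.
\end{proof}

\subsection{Bounding the Predictive Mixture with the Second Moment Method}

Let $(x,y)$ be a fresh sample, and put
\[
\delta_j(r)=\log\Big(1+\frac{e_j(r)}\Delta\Big)-2I(W;y\mid x,D_{j,r}).
\]
Gaussians maximize entropy at a given variance, so $0\le\delta_j(r)\le C$.

\begin{lemma}
\label{lem:clt}
For every fixed $R$, we have $\max_j\int_0^R\delta_j(r)\,dr\to0$.
\end{lemma}

\begin{proof}
We begin with a central limit estimate in $x$. Let $F$ be smooth and centered, with $\|\nabla F\|\le A_1$ and $\|\nabla^2F\|_{\op}\le A_2$ everywhere. Let $P_u$ be the Ornstein--Uhlenbeck semigroup and put $S=\la\nabla F,\int_0^\infty e^{-u}P_u\nabla F\,du\ra$. Gaussian integration by parts gives $\E_x[F\varphi(F)]=\E_x[S\varphi'(F)]$ for smooth Lipschitz $\varphi$. In particular $\E_xS=\|F\|^2$. Also $\|\nabla S\|\le2A_1A_2$, so $\Var S\le4A_1^2A_2^2$. The function $\chi(\omega)=\E_xe^{i\omega F}$ therefore satisfies $|\chi'+\omega\|F\|^2\chi|\le2|\omega|A_1A_2$. Integrating,
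\begin{equation}
\label{eq:clt}
\big|\E_xe^{i\omega F}-e^{-\omega^2\|F\|^2/2}\big|\le\omega^2A_1A_2 .
\end{equation}

Suppose first that $\sigma$ is smooth with bounded first and second derivatives. Then $\|\nabla f_W\|\le C\|W\|_{\op}$ and $\|\nabla^2f_W\|_{\op}\le Ck^{-1/2}\|W\|_{\op}^2$. These bounds pass to $m$ by taking posterior expectations. For $F=f-f'$ and $F=f-m$, we obtain
\begin{equation}
\label{eq:clt2}
\E\big|\E_xe^{i\omega F}-e^{-\omega^2\|F\|^2/2}\big|\to0 .
\end{equation}
This argument uses no property of the data. For Lipschitz $\sigma$, keep the data fixed and replace $\sigma$ in $F$ by a centered mollification $\tilde\sigma$. By \eqref{eq:tensor}, $F$ changes by at most $C\|\sigma-\tilde\sigma\|$ in root mean square. Both terms in \eqref{eq:clt2} are $|\omega|$-Lipschitz in $F$, so \eqref{eq:clt2} holds for $\sigma$ as well.

By Lemma~\ref{lem:theta} and boundedness of $\delta_j$, it suffices to show that $\delta_j(r)\to0$ along any sequence $(d,j,r)$ with $\theta_j(r)\to0$. We may assume that $e_j(r)$ tends to a limit $v$. Let $\nu$ be the law of $f(x)-m(x)$ given $(x,D_{j,r})$, and let $\hat\nu$ be its characteristic function. Expanding the square with two replicas,
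\[
\E\big|\hat\nu(\omega)-e^{-\omega^2v/2}\big|^2
=\E e^{i\omega(f-f')(x)}-2e^{-\omega^2v/2}\,\mathrm{Re}\,\E e^{i\omega(f-m)(x)}+e^{-\omega^2v}.
\]
Since $\theta_j(r)\to0$, we have $\|f-m\|^2\to v$ and $\|f-f'\|^2\to2v$ in probability. By \eqref{eq:clt2}, the display tends to $0$ for every $\omega$.

Thus $\nu\to\cN(0,v)$ weakly in probability. The expected fourth moment of $\nu$ is bounded, so the quadratic Wasserstein distance from $\nu$ to $\cN(0,v)$ tends to $0$ in $L^2$. Applying \eqref{eq:continuity} to an optimal coupling gives $I(W;y\mid x,D_{j,r})\to\frac12\log(1+v/\Delta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:samples}]
Apply Lemma~\ref{lem:interp} with
\[
F_j(r)=\frac2NI(W;D_{j,r}),\qquad h=\frac1N,\qquad\ell=n,\qquad H(e)=\log(1+e/\Delta).
\]
Then $F_j'=e_j$ and $T\to\alpha$. By the chain rule, the $\delta_j$ of that lemma is the one above, so $\bar\delta\to0$. Substituting $r=\alpha/(\Delta+e)$ gives the stated expression, minimized over $r\in[\alpha/(\Delta+K),\alpha/\Delta]$. Its derivative in $r$ is $\frac12(e_0(r)+\Delta-\alpha/r)$, so this is also the minimum over all $r>0$.
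\end{proof}

\subsection{Removing the Gaussian Observations}

\begin{lemma}
\label{lem:stability}
For $n\le CN$,
\begin{equation}
\label{eq:stability}
\frac1N\sum_{j<n}\big(\mmse(f_W\mid D_j)-e_j(r)\big)\le C\sqrt{r+t}.
\end{equation}
Consequently,
\begin{equation}
\label{eq:area}
\cI_d(\alpha)=\frac12\int_0^\alpha\log\Big(1+\frac{\cE_d(u)}\Delta\Big)\,du+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $V$ denote the two Gaussian observations, and put $I_j=I(V;y_{j+1}\mid x_{j+1},D_j)$. Then
\[
\sum_{j<n}I_j=I(V;D_n)\le I(V;W)\le C(r+t)N .
\]
For laws $P,P'$ on $\R$, the Cauchy--Schwarz and Pinsker inequalities give
\[
(\E_Py-\E_{P'}y)^2\le(\E_Py^2+\E_{P'}y^2)\sqrt{2\,\KL(P\,\|\,P')}.
\]
Apply this to the predictive laws of $y_{j+1}$ with and without $V$. The expected left side is the $j$th summand in \eqref{eq:stability}. Since $\E y_{j+1}^4\le C$, the expected right side is at most $C\sqrt{I_j}$. Summing over $j$ and using Cauchy--Schwarz proves \eqref{eq:stability}.

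Now set $t=0$. In the notation of the last proof,
\[
F_n(r)-F_0(r)=\frac1N\sum_{j<n}\big(H(e_j(r))-\delta_j(r)\big).
\]
Average over $r\in[0,\eta]$. The left side is $2\cI_d(\alpha)+O(\eta)$. By \eqref{eq:stability} and Lemma~\ref{lem:clt}, the right side is $\int_0^\alpha H(\cE_d(u))\,du+O(\sqrt\eta)+o(1)$. Let $\eta\to0$.
\end{proof}

\section{Sharp Bounds on the Higher Order Terms}
\label{sec:higher}

Fix $\lambda\ge0$ and $\xi(q)=\sum_{p\ge3}a_pq^p$, where $a_p\ge0$ and $\sum_ppa_p<\infty$. Let $\Xi(W)=(\sqrt{a_p}\,T_p(W))_{p\ge3}$. For $u\in[0,1]$ and $s\ge0$, let $D^{u,s}$ consist of three observations: of $WW^\top$ at strength $\lambda d/2$, of $W$ at strength $sd$, and of $\Xi$ at strength $uN$.

\begin{proposition}
\label{prop:higher}
We have
\[
\frac1NI(W;D^{1,0})=\min_{0\le q\le1}\Big\{\phi_d(\lambda,q)+\frac12\big(\xi(1)-\xi(q)\big)\Big\}+o(1).
\]
Along a regular sequence, the same holds with $\phi$ in place of $\phi_d$.
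\end{proposition}

Throughout this section we condition the prior on $\Omega=\{\|W\|_{\op}\le K_0\}$. All inputs have norm at most $d^C$ and $\P(\Omega^c)\le e^{-cd}$, so this changes each mutual information by $O(1)$. The conditioned prior is invariant under permutations and sign changes of the columns, so $\E W^\top W=I_k$. Estimates are uniform over $u\in[0,1]$ and $s\le C$. For fixed $u$, write
\[
q(s)=1-\frac1k\mmse(W\mid D^{u,s}).
\]
This is nondecreasing in $s$, with values in $[0,1]$.

\subsection{Exponential Tail Bounds for Every Linear Image}

\begin{lemma}
\label{lem:tails}
Fix $\eps,\eta\in(0,1]$ and put $q_+=q(s+\eta)$. There is $c>0$ such that the following holds for large $d$. Let $A\in\R^{k\times k}$ be deterministic with $\|A\|_{\op}\le1$, and let $\hat\Theta$ be a function of $D^{u,s}$ and of independent randomness. Then with probability at least $1-e^{-cN}$,
\[
\|WA\|^2\le\|A\|^2+\eps k\qquad\text{and}\qquad\|WA-\hat\Theta\|^2\ge(1-q_+)\|A\|^2-\eps k .
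\]
\end{lemma}

\begin{proof}
A Lipschitz function on $\Omega$ extends to the product of spheres with the same constant. Since $\P(\Omega)\ge\frac12$, the conditioned prior has the same concentration property up to constants. The function $\|WA\|^2$ is $2\sqrt k$-Lipschitz and has mean $\|A\|^2$. This gives the first bound.

Let $V$ be an observation of $WA$ at strength $\eta d$. We claim that for every $\eps'>0$, both $\ii(W;D^{u,s})$ and $\ii(W;D^{u,s},V)$ lie within $\eps'N$ of their means, except with probability $e^{-cN}$.

Each has the form \eqref{eq:density}, with $\|\Phi\|\le C\sqrt N$ on $\Omega$ by \eqref{eq:tensor}. Given $W$, it is a $C\sqrt N$-Lipschitz function of $Z$, so Gaussian concentration applies. Its conditional mean is $\psi(\Phi(W))$, where
\[
\psi(v)=-\E_Z\log\int\exp\Big(\la\Phi(w)-v,Z\ra-\frac12\|\Phi(w)-v\|^2\Big)\,dP(w).
\]
The gradient $\nabla\psi(v)$ is $v$ minus an average of values of $\Phi$. So $\psi$ is $C\sqrt N$-Lipschitz on a centered ball containing $\Phi(\Omega)$. Let $\bar\Phi$ be $\Phi$ with the tensors of order above $\bar p$ set to zero. By \eqref{eq:tensor},
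\[
|\psi(\Phi(W))-\psi(\bar\Phi(W))|\le CN\Big(\sum_{p>\bar p}a_p\Big)^{1/2},
\]
which is at most $\eps'N/10$ for a large fixed $\bar p$. Again by \eqref{eq:tensor}, $\bar\Phi$ is $C\sqrt d$-Lipschitz on $\Omega$. Hence $\psi\circ\bar\Phi$ is $C\sqrt{Nd}$-Lipschitz, and concentration in $W$ proves the claim.

Lemma~\ref{lem:converse} with $L=\eps\eta N/12$ now shows that, except with probability $e^{-cN}$,
\[
\|WA-\hat\Theta\|^2\ge\mmse(WA\mid D^{u,s},V)-\eps k/2 .
\]
Since $\|A\|_{\op}\le1$, we can simulate $V$ from an observation of $W$ at strength $\eta d$, by multiplying by $A$ and adding noise. The $\mmse$ above is therefore at least $\Tr(A^\top\Sigma A)$, where
\[
\Sigma=\E(W-M_+)^\top(W-M_+),\qquad M_+=\E[W\mid D^{u,s+\eta}].
\]
By permutation symmetry, $\Sigma$ has diagonal entries $1-q_+$ and a constant off-diagonal entry $\zeta$. Since $0\preceq\Sigma\preceq I_k$, we have $|\zeta|\le1/(k-1)$. Thus $\Tr(A^\top\Sigma A)\ge(1-q_+)\|A\|^2-2$, and the second bound follows.
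\end{proof}

\subsection{The Coupled Overlap Is Scalar in $\ell^3$}

\begin{lemma}
\label{lem:overlap}
Fix $\eta\in(0,1]$. Let $W,W'$ be replicas given $D^{u,s}$, and put $Q=W^\top W'$, $q=q(s)$ and $q_+=q(s+\eta)$. Then, with $C$ independent of $\eta$,
\[
\frac1k\,\E\sum_{a,b}|Q_{ab}-q\delta_{ab}|^3\le C\sqrt{q_+-q}+o(1).
\]
\end{lemma}

\begin{proof}
\emph{The patterns.}
Every row and column of $Q$ has squared norm at most $K_0^2$. Let $\tilde Q$ be $Q$ with each entry rounded toward zero to a multiple of $\kappa=d^{-1/4}$, and define
\[
B_{ab}=K_0^{-2}\,\tilde Q_{ab}|\tilde Q_{ab}| .
\]
The absolute row and column sums of $B$ are at most $1$, so $\|B\|_{\op}\le1$. The matrix $\tilde Q$ has at most $K_0^2k/\kappa^2$ nonzero entries. Hence $B$ ranges over a deterministic set of size $\exp(O(d^{3/2}\log d))$.

For each $B$ in this set, use the singular value decomposition to write $B=A_1A_2^\top$, with $\|A_i\|_{\op}\le1$ and $\|A_i\|^2=\|B\|_*$. Let $\cA$ consist of $I_k$ and of all the matrices $B$, $B^\top$, $A_i$ and $A_iA_i^\top$. Then $|\cA|=e^{o(N)}$.

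\emph{A good event.}
Fix $\eps\in(0,1]$. Put $\tau=\sqrt{q_+-q+\eps}$ and $M=\E[W\mid D^{u,s}]$. The replica $W'$ is a randomized function of the data. By Lemma~\ref{lem:tails} and a union bound, with probability $1-o(1)$ the following hold for all $A\in\cA$, and also with $W$ and $W'$ exchanged:
\begin{align}
&\|WA\|^2\le\|A\|^2+\eps k,\qquad\|WA-MA\|^2\ge(1-q_+)\|A\|^2-\eps k,\label{eq:good1}\\
&\|W-M\pm\tau U\|^2\ge(1-q_+-\eps)k\qquad\text{for }U\in\{MA,\,W'A\}.\label{eq:good2}
\end{align}
Let $X=(\frac1k\|W-M\|^2-1+q_++\eps)_+$, define $X'$ from $W'$ in the same way, and put
\[
\beta=\frac{X+X'}{2\tau}+\frac\tau2 .
\]
The quantity inside the positive part is bounded and has mean $\tau^2$. By \eqref{eq:good1} with $A=I_k$, it is nonnegative on the good event. So $\E X\le\tau^2+o(1)$ and $\E\beta\le\frac32\tau+o(1)$.

\emph{The bound on the good event.}
Each $U$ in \eqref{eq:good2} has $\|U\|^2\le k$. Expanding the square gives $|\la W-M,U\ra|\le\beta k$, and likewise with the replicas exchanged. Combining this with \eqref{eq:good1},
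\[
\|MA_i\|^2=\|WA_i\|^2-\|WA_i-MA_i\|^2-2\la W-M,MA_iA_i^\top\ra\le q_+\|B\|_*+2(\eps+\beta)k .
\]
These bounds hold for every pattern, so we may apply them to the realized one:
\begin{equation}
\label{eq:QB}
\la Q,B\ra=\la W-M,W'B^\top\ra+\la MB,W'-M\ra+\la MA_1,MA_2\ra\le q_+\|B\|_*+(4\beta+2\eps)k .
\end{equation}
Let $S_a=\sum_b|Q_{ab}|^3$ and $S=\sum_aS_a$. Since $Q_{ab}^2-\tilde Q_{ab}^2\le2\kappa|Q_{ab}|$, we have
\[
K_0^2\la Q,B\ra\ge S-2\kappa K_0^2k .
\]
The nuclear norm is at most the sum of the Euclidean norms of the rows. By Young's inequality,
\[
K_0^2\,q_+\|B\|_*\le q_+\sum_a\Big(\sum_bQ_{ab}^4\Big)^{1/2}\le\sum_aq_+S_a^{2/3}\le\frac k3q_+^3+\frac23S .
\]
Inserting both bounds in \eqref{eq:QB} gives $S\le kq_+^3+C(\beta+\eps+\kappa)k$.

\emph{Conclusion.}
We always have $S\le K_0^2k$, so the complement of the good event contributes $o(k)$ to $\E S$. Therefore $\frac1k\E S\le q^3+C\tau+o(1)$. For $q\ge0$ and $x\in\R$,
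\[
|x|^3\ge q^3+3q^2(x-q)+\frac14|x-q|^3 .
\]
Apply this to $x=Q_{aa}$, whose mean is $q$. We obtain
\[
\frac1{4k}\,\E\sum_{a,b}|Q_{ab}-q\delta_{ab}|^3\le\frac1k\E S-q^3\le C\sqrt{q_+-q+\eps}+o(1).
\]
Let $\eps\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:higher}}

Apply Lemma~\ref{lem:interp} with $K=1$ and
\[
F_j(s)=\frac2NI(W;D^{jh,s}),\qquad h=d^{-3},\qquad\ell=d^3,\qquad H(e)=\xi(1)-\xi(1-e).
\]
Take $u=jh$. Then $F_j'(s)=1-q(s)$. Since $\Xi$ is bounded on $\Omega$ and $hN\to0$, \eqref{eq:immse} gives
\[
\frac{F_{j+1}(s)-F_j(s)}h=\mmse(\Xi\mid D^{u,s})+o(1)=\xi(1)-\frac1k\E\sum_{a,b}\xi(Q_{ab})+o(1).
\]
The function $\xi$ is Lipschitz on $[-1,1]$ and satisfies $|\xi(x)|\le\xi(1)|x|^3$. Use the first property for $a=b$ and the second for $a\ne b$. Lemma~\ref{lem:overlap} then gives
\[
|\delta_j(s)|\le C\big(q(s+\eta)-q(s)\big)^{1/6}+o(1).
\]
By monotonicity of $q$ and H\"older's inequality, $\bar\delta\le C\eta^{1/6}+o(1)$ for every $\eta$. Hence $\bar\delta\to0$, and
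\begin{equation}
\label{eq:lax}
\frac2NI(W;D^{1,0})=\min_{0\le e\le1}\big\{F_0(H'(e))+H(e)-eH'(e)\big\}+o(1).
\end{equation}

Next we replace $F_0$ by $2\iota_d(\lambda,\cdot)$. Remove the conditioning on $\Omega$, and couple the weights by $\tilde w_a=\|\tilde w_a\|w_a$. Then $\E\|\tilde W-W\|^2$ and $\E\|\tilde W\tilde W^\top-WW^\top\|^2$ are $O(1)$. By \eqref{eq:continuity}, $F_0(s)=2\iota_d(\lambda,s)+o(1)$ uniformly for bounded $s$. Formula \eqref{eq:lax} involves only $s\le\xi'(1)$. So we may use $F=2\iota_d(\lambda,\cdot)$ in place of $F_0$, or $F=2\iota(\lambda,\cdot)$ along a regular sequence.

Finally, for any concave $F$ with slopes in $[0,1]$,
\[
\min_e\big\{F(H'(e))+H(e)-eH'(e)\big\}=\min_e\Big\{\sup_{s\ge0}\big(F(s)-se\big)+H(e)\Big\}.
\]
The left side is at most the right, by taking $s=H'(e)$. Conversely, given $e$, put $s=H'(e)$ and let $e'$ be the right derivative of $F$ at $s$. The supremum for $e'$ is attained at $s$, and $H(e')\le H(e)+s(e'-e)$. So the right side at $e'$ is at most the left side at $e$. Substituting $e=1-q$ completes the proof. \qed

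\section{Proofs of the Main Theorems}
\label{sec:proofs}

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:observables}}

An observation of $f_W$ at strength $rN$ is equivalent to independent observations of each $T_{p'}$, $p'\ge1$, at strength $c_{p'}^2rN$. The observation of $T_1\in\R^d$ carries at most $\frac d2\log(1+Cd)=o(N)$ information. The observation of $T_2$ is an observation of $WW^\top$ at strength $\lambda d/2$, with $\lambda=2c_2^2r$. Proposition~\ref{prop:higher} with $\xi(q)=rg(q)+tq^p$ gives
\[
\frac1NI(W;D_{0,r})=\min_q\Big\{\phi_d(2c_2^2r,q)+\frac r2\big(g(1)-g(q)\big)+\frac t2(1-q^p)\Big\}+o(1).
\]
The left side and the minimum are nondecreasing and uniformly Lipschitz in $r$. Hence the error is uniform on bounded intervals, and the minimum over $r$ in Proposition~\ref{prop:samples} is attained in a fixed compact interval for both. That proposition yields
\begin{equation}
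\label{eq:enriched}
\cI_d(\alpha,t):=\frac1NI(W;D_{n,0})=\min_{r,q}\Big\{\Psi_d(\alpha;r,q)+\frac t2(1-q^p)\Big\}+o(1).
\end{equation}
Along a regular sequence the same holds with $\Psi$. Taking $t=0$ proves Theorem~\ref{thm:main} and Theorem~\ref{thm:observables}(a).

\paragraph{Proof of (b).}
Let
\[
J(r)=\min_q\Big\{\phi(2c_2^2r,q)+\frac r2\big(g(1)-g(q)\big)\Big\}.
\]
This function is nondecreasing and $\frac12(c_2^2+g(1))$-Lipschitz. The first coordinates of the minimizers of $\Psi$ form the set $\cR(\alpha)$ of minimizers of
\begin{equation}
\label{eq:rproblem}
r\mapsto J(r)+\frac{r\Delta}2-\frac\alpha2\log r .
\end{equation}
Therefore
\begin{equation}
\label{eq:rrange}
\cR(\alpha)\subseteq\Big[\frac\alpha{\Delta+c_2^2+g(1)},\ \frac\alpha\Delta\Big].
\end{equation}
If $r\in\cR(\alpha)$ and $r'\in\cR(\alpha')$, adding the two optimality inequalities gives $(\alpha'-\alpha)\log(r'/r)\ge0$. So $\cR$ is monotone, and it is a singleton outside a countable set. Where it is a singleton, the envelope theorem shows that $\cI$ is differentiable, with $\cI'(\alpha)=\frac12\log\frac\alpha{r_*\Delta}$.

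The integral in \eqref{eq:area} is a concave function of $\alpha$ that converges to $\cI$. Its one-sided derivatives therefore converge wherever $\cI$ is differentiable. This gives $\cE_d(\alpha)\to\alpha/r_*-\Delta$.

\paragraph{Proof of (c).}
Write $m_d(\alpha,t)=\mmse(T_p\mid D_{n,0})$, so that $m_d(\alpha,0)=1-\rho_{p,d}(\alpha)+o(1)$. By \eqref{eq:immse},
\begin{equation}
\label{eq:sandwich}
m_d(\alpha,t)\le\frac2t\big(\cI_d(\alpha,t)-\cI_d(\alpha,0)\big)\le m_d(\alpha,0).
\end{equation}
Let $(r_t,q_t)$ minimize $\Psi+\frac t2(1-q^p)$. By \eqref{eq:enriched}, the middle term of \eqref{eq:sandwich} has a limit between $1-q_t^p$ and $1-q_*(\alpha)^p$. Since $\Psi$ is lower semicontinuous, every limit point of $(r_t,q_t)$ as $t\to0$ minimizes $\Psi$. Hence $\limsup_{t\to0}q_t\le q_*(\alpha)$, and the right inequality gives $\limsup\rho_{p,d}(\alpha)\le q_*(\alpha)^p$.

Now let $c_p\ne0$. An extra observation cannot increase the error in any Hermite component. So \eqref{eq:stability} with $r=0$ implies
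\[
c_p^2\int_0^\alpha\big(m_d(u,0)-m_d(u,t)\big)\,du\le C\sqrt t .
\]
Also $m_d(\alpha,0)\le m_d(u,0)$ for $u\le\alpha$. Average this over $u\in[\alpha-\eta,\alpha]$ and use the left inequality of \eqref{eq:sandwich}. Letting $d\to\infty$ and then $t\to0$ gives
\[
\liminf\rho_{p,d}(\alpha)\ge\frac1\eta\int_{\alpha-\eta}^\alpha q_*(u)^p\,du .
\]
The function $q_*$ is upper semicontinuous, hence measurable. The claim follows at every Lebesgue point of $q_*^p$. \qed

\subsection{Analysis of the Matrix Model}

Let $\Gamma(\lambda,q)=\phi(\lambda,q)-\iota_0(\lambda)$. This is the cost of reaching overlap $q$, and $\Gamma(\lambda,0)=0$. The transition is discontinuous because this cost is at least quadratic in $q$, while the gain $g(q)$ is at most cubic.

\begin{lemma}
\label{lem:cost}
The function $\Gamma$ is nonincreasing in $\lambda$, and
\[
\frac{\gamma q^2}{16(1+\gamma)}\le\Gamma(\lambda,q)\le\frac12\big(-q-\log(1-q)\big).
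\]
\end{lemma}

\begin{proof}
Let $Y$ and $R$ be the two observations in the matrix model, so that
\[
\iota_d(\lambda,s)-\iota_d(\lambda,0)=\frac1NI(\tilde W;R\mid Y).
\]
By \eqref{eq:immse}, this is an integral over $s$ of mean square errors, so it is nonincreasing in $\lambda$. At $\lambda=0$ it equals $\frac12\log(1+s)$. Optimizing over $s$ gives the monotonicity and the upper bound.

For the lower bound, reveal $\bar W=\tilde WO^\top$, where $O$ is an independent Haar orthogonal $k\times k$ matrix. The observation $Y$ depends on $\tilde W$ only through $\bar W$, and $O$ is independent of $\bar W$. Bounding KL divergence by $\log(1+\chi^2)$,
\[
I(\tilde W;R\mid Y)\ge I(\tilde W;R\mid\bar W)=\frac{sN}2-\E\,\KL(P_{R\mid\bar W}\,\|\,P_{G'})
\ge\frac{sN}2-\E\log\E_Oe^{sd\,\Tr(\bar W^\top\bar WO)} .
\]
Realize $O$ as the polar factor of a $k\times k$ standard Gaussian matrix $X$. Then $\E[X\mid O]=b_kO$, where $b_k/\sqrt k\to8/(3\pi)$ by the quarter-circle law. By Jensen's inequality, the last logarithm is at most $s^2d^2\|\bar W^\top\bar W\|^2/(2b_k^2)$. We have $\E\|\bar W^\top\bar W\|^2=k(1+\gamma+o(1))$, and $2b_k^2\ge1.4k$ for large $d$. Hence
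\[
\iota(\lambda,s)-\iota_0(\lambda)\ge\frac s2-\frac{1+\gamma}\gamma s^2 .
\]
Take $s=\gamma q/(4(1+\gamma))$ in the definition of $\phi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:transition} and Corollary~\ref{cor:explicit}}

Write $J(r)=\iota_0(2c_2^2r)+\frac r2g(1)-\Lambda(r)$, where
\[
\Lambda(r)=\max_{0\le q\le1}\Big\{\frac r2g(q)-\Gamma(2c_2^2r,q)\Big\}\ge0 .
\]
If $q$ is a maximizer at $r$ and $r'>r$, monotonicity of $\Gamma$ gives
\begin{equation}
\label{eq:growth}
\Lambda(r')\ge\Lambda(r)+\frac{r'-r}2g(q).
\end{equation}
Since $g(q)\le g(1)q^3$, the lower bound in Lemma~\ref{lem:cost} shows that
\begin{equation}
\label{eq:gap}
\text{every nonzero maximizer at $r$ satisfies } q\ge r_0/r .
\end{equation}
The upper bound in that lemma shows that $\Lambda(r)>0$ for $r>r_1$. Therefore $r_c=\sup\{r:\Lambda(r)=0\}$ lies in $[r_0,r_1]$. By \eqref{eq:growth}, $q=0$ is the only maximizer when $r<r_c$. When $r>r_c$, it is not a maximizer.

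Letting $r\downarrow r_c$ in \eqref{eq:growth} and using \eqref{eq:gap} gives
\[
\Lambda(r')\ge\frac{r'-r_c}2\,g(r_0/r_c)\qquad\text{for }r'>r_c .
\]
The function $J$ is concave, being a limit of mutual informations that are concave in $r$. Since $\iota_0$ is also concave, the left derivative of $J$ at $r_c$ strictly exceeds its right derivative. It follows that $r_c$ never minimizes \eqref{eq:rproblem}.

Define $\asp=\sup\{\alpha:\cR(\alpha)\subset(0,r_c)\}$. By \eqref{eq:rrange}, $\asp\in[\alpha_-,\alpha_+]$. By monotonicity of $\cR$, we have $\cR(\alpha)\subset(0,r_c)$ for $\alpha<\asp$, and $\cR(\alpha)\subset(r_c,\infty)$ for $\alpha>\asp$.

\paragraph{Proof of (a).}
For $\alpha<\asp$, every minimizer of $\Psi$ has $r<r_c$ and hence $q=0$. Apply Theorem~\ref{thm:observables}(a) and (c).

\paragraph{Proof of (b).}
For $\alpha>\asp$, no minimizer has $q=0$, so $\cI(\alpha)<\cI_0(\alpha)$. By \eqref{eq:gap} and \eqref{eq:rrange}, $q_*(\alpha')\ge\alpha_-/\alpha'$ for every $\alpha'>\asp$. Apply Theorem~\ref{thm:observables}(c) at points $\alpha'\downarrow\asp$, and use that $\rho_{p,d}$ is nondecreasing.

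\paragraph{Proof of (c).}
Let $r_-$ and $r_+$ be the left and right limits of $r_*$ at $\asp$. By continuity of \eqref{eq:rproblem}, both belong to $\cR(\asp)$, so neither equals $r_c$. Thus $r_-<r_c<r_+$. By Theorem~\ref{thm:observables}(b), the limiting error drops by $\asp(1/r_--1/r_+)>0$.

\paragraph{Proof of the corollary.}
Let $\alpha<\alpha_-$. By part (a), along every regular subsequence the minimizers of $\Psi$ are exactly the pairs $(r,0)$ with $r$ a minimizer of $\Psi_0$. The limits in Theorem~\ref{thm:observables} are then the same along all regular subsequences, so they hold along the full sequence. The equation for $r$ is $\partial_r\Psi_0=0$, written out using \eqref{eq:iota0}. \qed

\appendix

\section{Deferred Proofs from Sections~\ref{sec:overview} and \ref{sec:samples}}
\label{app:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:interp}]
Let $L(v)=\max_{e\in[0,K]}\{H(e)-ve\}$. This function is convex, and $L(H'(e))=H(e)-eH'(e)$.

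\emph{Upper bound.}
Fix $e$ and put $v=H'(e)$. By the definition of $L$ and concavity of $F_j$,
\begin{align*}
F_{j+1}(r)&\le F_j(r)+hvF_j'(r)+hL(v)+h|\delta_j(r)|\\
&\le F_j(r+hv)+hL(v)+h|\delta_j(r)|+hv\big(F_j'(r)-F_j'(r+hv)\big).
\end{align*}
The integral of the last term over $r\ge0$ is at most $Kh^2v^2$. Iterate from $j=\ell-1$ down to $0$, and average over the starting point $r\in[0,\eta]$. Since $F_\ell(0)\le F_\ell(r)$ and $F_0(r+Tv)\le F_0(Tv)+K\eta$, the upper bound follows.

\emph{Lower bound.}
Start from $r_\ell=r\in[0,\eta]$, and define downward in $j$
\[
v_j=H'\big(F_j'(r_{j+1})\big),\qquad r_j=r_{j+1}+hv_j .
\]
By concavity of $F_j$,
\begin{align*}
F_{j+1}(r_{j+1})&=F_j(r_{j+1})+hv_jF_j'(r_{j+1})+hL(v_j)-h\delta_j(r_{j+1})\\
&\ge F_j(r_j)+hL(v_j)-h|\delta_j(r_{j+1})| .
\end{align*}
Let $\bar v$ be the average of the $v_j$. By the intermediate value theorem, $\bar v=H'(e)$ for some $e$. Summing over $j$ and using convexity of $L$,
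\[
F_\ell(0)+K\eta\ge F_\ell(r)\ge F_0(T\bar v)+TL(\bar v)-h\sum_{j<\ell}|\delta_j(r_{j+1})| .
\]
The sum of the first two terms on the right is at least the minimum in the statement. The function $H'\circ F_j'$ is nondecreasing, so each map $r\mapsto r_j$ is increasing and does not shrink distances. It therefore sends Lebesgue measure on $[0,\eta]$ to a measure of density at most $1$ on $[0,1+TH'(0)]$. After averaging over $r$, the last term is at most $T\bar\delta/\eta$ in absolute value.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:variance}]
Given the inputs $x_i$, the variable $\ii=\ii(W;D_{j,r})$ has the form \eqref{eq:density} with
\[
\Phi(w)=\Big(\Delta^{-1/2}\big(f_w(x_i)\big)_{i\le j},\ \sqrt{rN}\,f_w,\ \sqrt{tN}\,T_p(w)\Big).
\]

\emph{Variance given $W$.}
We apply the Efron--Stein inequality to $j+1$ independent blocks: the $j$ samples, and the noise in the two Gaussian observations. Deleting sample $i$ changes $\ii$ by
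\[
-\frac{z_i^2}2-\log\E'\exp\Big(-\frac{(y_i-f_{W'}(x_i))^2}{2\Delta}\Big),
\]
where $\E'$ averages over a posterior sample $W'$ given the remaining data. This quantity lies between $-z_i^2/2$ and $\E'(y_i-f_{W'}(x_i))^2/(2\Delta)$. Its second moment is $O(1)$, because $\E f_W(x)^4\le C$.

The gradient of $\ii$ in the last block is the corresponding part of $\Phi(W)-\E[\Phi(W)\mid D_{j,r}]$. Its expected squared norm is $O(N)$, and the Gaussian Poincar\'e inequality applies. Hence $\E\,\Var(\ii\mid W)\le CN$.

\emph{Variance of the conditional mean.}
Let $\psi(W)=\E[\ii\mid W]$. Differentiate in $W$ along a tangent vector of unit Frobenius norm. The derivatives of $f_W$ and $T_p$ satisfy $\|\dot f\|\le\mathrm{Lip}(\sigma)$ and $\|\dot T_p\|\le p$. From \eqref{eq:density},
\[
\dot\psi=\E\Big[\frac j\Delta\big(y_1-m(x_1)\big)\dot f(x_1)+rN\la f-m,\dot f\ra+tN\big\la T_p-\E[T_p\mid D_{j,r}],\dot T_p\big\ra\ \Big|\ W\Big].
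\]
The three residuals have bounded second moments and do not depend on the tangent vector. Cauchy--Schwarz therefore gives $\E\|\nabla\psi\|^2\le CN^2$. By the Poincar\'e inequality on the product of spheres, $\Var\psi\le CN^2/(d-1)\le Cd^3$.
\end{proof}

\end{document}
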